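\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\scrX}{\mathscr{X}}
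\newcommand{\scrP}{\mathscr{P}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Dstar}{\mathsf{D}^{\times}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Pbar}{\overline{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\Ddr}{D_{\mathrm{dR}}}
\newcommand{\Dlog}{D_{\mathrm{dR},\log}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{A short proof of $p$-adic Borel extension\\ for Shimura varieties and period images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bakker, Oswal, Shankar and Yao proved that, for large $p$, a rigid-analytic map from a punctured polydisc to a Shimura variety over a discretely valued $p$-adic field extends to the Baily--Borel compactification. They proved a similar statement for geometric period images under a good reduction hypothesis. We give a short proof of their theorem. The lattice in the $p$-adic local system puts a norm on the Griffiths bundle. This norm produces bounded homogeneous coordinates for the map, and these extend by the Riemann extension theorem. No crystalline or prismatic theory is used. The same argument gives extension to the Baily--Borel compactification at every prime and, for period images, with no reduction hypothesis.
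\end{abstract}

\section{Introduction}

In this paper we give a short proof of the $p$-adic extension theorem for Shimura varieties and geometric period images. The model for that theorem is a result over $\C$ from 1972.

\begin{theorem*}[Borel \cite{Borel}]
A holomorphic map from a product of discs and punctured discs to a Shimura variety of torsion-free level extends to a holomorphic map from the full polydisc to the Baily--Borel compactification.
\end{theorem*}

Write $\sD$ for the rigid-analytic closed unit disc and $\Dstar=\sD\setminus\{0\}$. The theorem we reprove is due to Bakker, Oswal, Shankar and Yao.

\begin{theorem}[{\cite[Theorem 1.1]{BOSY}}]\label{thm:main}
Let $X$ be a Shimura variety or a geometric period image, of torsion-free level and defined over a number field $E$. There is an integer $N\geq 1$ such that the following holds for every prime $p\nmid N$, every discretely valued $p$-adic field $F\supset E$, and every rigid-analytic map $f:(\Dstar)^a\times\sD^b\to X_F^\an$ over $F$.
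\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $X$ is a Shimura variety, $f$ extends to a map $\sD^{a+b}\to X_F^{\BB,\an}$.
\item If $X$ is a geometric period image and the image of $f$ meets the good reduction locus, $f$ extends to a map $\sD^{a+b}\to X_F^\an$.
\end{enumerate}
\end{theorem}

The terms have the same meaning as in \cite{BOSY}, and are recalled in Sections \ref{sec:setup} and \ref{sec:good}.

\subsection{Other results}

Our proof uses the integer $N$ only to keep the map in (2) away from the boundary. It therefore yields more. Below, $X^\BB$ denotes the compactification of \cite{BFMT} when $X$ is a period image.

\begin{theorem}\label{thm:allp}
Let $X$ and $E$ be as in Theorem \ref{thm:main}, let $p$ be any prime, and let $F\supset E$ be a discretely valued $p$-adic field. Let $B$ be a smooth rigid-analytic variety over $F$ and $\Delta\subset B$ a strict normal crossings divisor. Then every rigid-analytic map $B\setminus\Delta\to X_F^\an$ over $F$ extends to a map $B\to X_F^{\BB,\an}$.
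\end{theorem}

\begin{corollary}\label{cor:alg}
With $X$ and $F$ as in Theorem \ref{thm:allp}, let $S$ be a reduced algebraic variety over $F$. Then every rigid-analytic map $S^\an\to X_F^\an$ over $F$ is algebraic.
\end{corollary}

\begin{remark}
Theorem \ref{thm:allp} confirms the expectation, stated in the introduction of \cite{BOSY}, that good reduction is not needed for extension. Its period image case depends on the preprint \cite{BFMT}. Our proof of Theorem \ref{thm:main} does not.
\end{remark}

\subsection{Outline of proof}

A map to projective space extends across a divisor as soon as it can be written as $[g_0:\dots:g_n]$ with $\max_i|g_i|$ bounded above and away from zero. Indeed, the $g_i$ then extend by the Riemann extension theorem, and they acquire no common zero. So we look for a section of $f^*\cO(-1)$ whose norm is bounded on both sides.

Suppose that $X$ is a Shimura variety. There is a de Rham $\Z_p$-local system $\bL$ on $X$ for which the first graded piece $\lambda$ of $\Ddr(\bL)$ is the inverse of the Griffiths bundle. A power of $\lambda$ is $\cO(-1)$ for a projective embedding of $X^\BB$. The fiber $\lambda_x$ at a classical point lies in $\bL_x\otimes C$, where $C$ is a completed algebraic closure of $F$, so the lattice $\bL_x$ gives it a norm. This norm depends only on the Galois representation $\bL_x$. It therefore commutes with pullback along every analytic map, however the map behaves near the boundary.

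We need one estimate (Proposition \ref{prop:bounded}): when the residues are nilpotent, a local generator of the canonical extension of $\lambda$ has norm bounded on both sides. We apply it twice. On a toroidal compactification of $X$, it shows that our norm is equivalent to the standard norm on $\cO(-1)$. On a Kummer cover of the polydisc, it shows that a generator of the canonical extension of $f^*\lambda$ gives the section we want.

Period images may be singular. We handle this, together with the Kummer cover, by multiplying the values of the section over the fibers of a finite \'etale map. Finally, for Theorem \ref{thm:main}(2), a short $\ell$-adic argument shows that if one value of $f$ has good reduction then all do.

\subsection{Previous work}

Non-archimedean Picard theorems were studied by Cherry and Ru \cite{CR}. Oswal, Shankar and Zhu \cite{OSZ} proved the extension theorem at all primes for Shimura varieties of abelian type, using Rapoport--Zink uniformization. Oswal and Pappas \cite{OP} treated local Shimura varieties.

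The only earlier proof of Theorem \ref{thm:main} that we know is the one in \cite{BOSY}. It first shows that a small punctured disc maps into a residue disc, using Fontaine--Laffaille modules, prismatic $F$-crystals, a constancy theorem for $F$-crystals, and weight filtrations on log crystals. It then passes to polydiscs by meromorphic extension and resolution of indeterminacies. None of these steps appears here. We retain two inputs that \cite{BOSY} uses in its last section: the logarithmic Riemann--Hilbert correspondence of Diao, Lan, Liu and Zhu \cite{DLLZ}, and the ampleness of the Griffiths bundle.

The norm we use is not new. It is the \emph{intrinsic norm} that Pila, Shankar and Tsimerman \cite{PST} introduced to define heights on Shimura varieties. Proposition \ref{prop:bounded} is in substance the simplest case of their analysis of that norm, which also rests on the Poincar\'e lemma. It is closely related to the Hodge--Tate filtration; see \cite[\S7]{Scholze} and \cite{RC}. We prove it in full. Our contribution is the observation that this estimate, used on both source and target, implies the extension theorem. The norm plays the part that the Hodge norm plays over $\C$ in \cite{Schmid,Mumford}.

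Realizing the Griffiths bundle as an extreme Hodge piece of a tensor construction is standard; see \cite[\S1]{BFMT}. Proposition \ref{prop:allgood} is proved for discs in \cite[\S3]{BOSY}, following \cite{OSZ}. We keep the two ideas of that proof, a N\'eron--Ogg--Shafarevich criterion from \cite{PST} and Deligne's semisimplicity theorem, but we replace formal models of annuli by a single Gauss point.

\subsection{Organization of the paper}

Section \ref{sec:setup} fixes notation and states the results we quote about $X$ and about de Rham local systems. Section \ref{sec:good} treats good reduction, and is needed only for Theorem \ref{thm:main}(2). Section \ref{sec:norm} proves the estimate for the intrinsic norm. Section \ref{sec:proof} deduces the theorems.

\section{Notations and set-up}\label{sec:setup}

\subsection{General notations}

Throughout, $F$ is a complete discretely valued extension of $\Q_p$, with algebraic closure $\Fbar$, and $C$ is the completion of $\Fbar$. We assume as usual that the residue field of $F$ is perfect; Remark \ref{rem:imperfect} removes this assumption. Rigid-analytic varieties are viewed as adic spaces, and a \emph{classical point} is an $\Fbar$-point. Local systems have finite free stalks. For a real-valued function $\varphi$, we write $\varphi\asymp1$ if $c^{-1}\leq\varphi\leq c$ for some constant $c\geq1$.

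A \emph{log smooth pair} $(M,D)$ is a smooth algebraic or rigid-analytic variety $M$ with a strict normal crossings divisor $D$, possibly empty. We put $M^\circ=M\setminus D$.

Let $M$ be a smooth rigid-analytic variety and $U$ the complement of a nowhere dense closed analytic subset. Then $U(\Fbar)$ is $p$-adically dense in $M(\Fbar)$. The \emph{Riemann extension theorem} \cite{Bartenwerfer} says that every bounded analytic function on $U$ extends uniquely to $M$.

\subsection{The $p$-adic Riemann--Hilbert correspondence}

Let $(M,D)$ be a rigid-analytic log smooth pair over $F$, and $\bL$ a $\Z_p$-local system on $M^\circ$. Then $\bL$ extends uniquely to a Kummer \'etale local system on $M$ \cite[Corollary 6.3.4]{DLLZlog}, and we write $\widehat\bL$ for the associated pro-Kummer \'etale sheaf. Let $\hO=\hO^+[1/p]$ be the completed structure sheaf on the pro-Kummer \'etale site. Let $\OB=\OB_{\mathrm{dR},\log}$ be the de Rham period sheaf, with its filtration and connection, and put $\OC=\gr^0\OB$. We use three general facts.

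\begin{enumerate}[label=(RH\arabic*),leftmargin=*]
\item\label{rh1} (\cite[Theorem 3.9]{LZ}; see also \cite[\S1]{DLLZ}.) The local system $\bL$ is de Rham if and only if its stalks at classical points are de Rham. On de Rham local systems, $\Ddr$ is a tensor functor to filtered flat bundles. The natural maps of period sheaves make it commute with pullback along maps of smooth varieties, and with extension of $F$.

\item\label{rh2} (\cite[Theorem 1.7]{DLLZ}.) Let $\bL$ be de Rham, and let $\Dlog(\bL)$ be the pushforward of $\widehat\bL\otimes\OB$ to the analytic site of $M$. It is a vector bundle with logarithmic connection extending $\Ddr(\bL)$. The eigenvalues of its residues lie in $\Q\cap[0,1)$, and it is the unique extension with this property. The filtration of $\OB$ induces on it a filtration by subbundles.

\item\label{rh3} (\cite[\S2.3 and Corollary 2.4.2]{DLLZ}.) The kernel of the map $\OC\to\gr^{-1}\OB\otimes\Omega^1_M(\log D)$ induced by the connection is $\hO$. Over the standard tower of finite Kummer \'etale covers attached to a toric chart, $\OC$ is a polynomial algebra over $\hO$. Toric charts exist \'etale locally on $M$.
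\end{enumerate}

\begin{definition}
Let $\bL$ be de Rham. We call $\bL$ \emph{unipotent} if the residues of $\Dlog(\bL)$ are nilpotent. We say that $\bL$ is \emph{of CY type} if $\Fil^0\Dlog(\bL)=\Dlog(\bL)$ and
\[
\lambda(\bL):=\gr^0\Dlog(\bL)
\]
is a line bundle on $M$.
\end{definition}

By \ref{rh1}, being of CY type can be checked on stalks at classical points of $M^\circ$.

\begin{lemma}\label{lem:unip}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Unipotent local systems are stable under duals, tensor products, exterior powers and Tate twists. On them, $\Dlog$ commutes with these operations, compatibly with filtrations.
\item Suppose that $M$ is affinoid and $D=\{z_1\cdots z_a=0\}$, where the $z_j$ are part of a system of \'etale coordinates. If $\bL$ is de Rham, then for some $m\geq1$ it becomes unipotent on the cover $\kappa:M_1\to M$ given by adjoining $z_1^{1/m},\dots,z_a^{1/m}$.
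\end{enumerate}
\end{lemma}

\begin{proof}
(1) These operations preserve nilpotence of residues, so the claim on connections follows from \ref{rh1} and the uniqueness in \ref{rh2}. The filtrations agree because a subbundle is determined by its restriction to $M^\circ$.

(2) Let $m$ be a common denominator of the finitely many eigenvalues of the residues. The residues of $\kappa^*\Dlog(\bL)$ then have integer eigenvalues. The natural map $\kappa^*\Dlog(\bL)\to\Dlog(\kappa^*\bL)$ is horizontal and is an isomorphism off the boundary, so the eigenvalues on the two sides agree modulo $\Z$. Those on the right lie in $[0,1)$, and hence vanish.
\end{proof}

\subsection{The set-up for Shimura varieties and period images}

In both cases $X/E$ comes with the following standard data.

\begin{enumerate}[label=(X\arabic*),leftmargin=*]
\item\label{x1} A projective log smooth pair $(\Pbar,D)$ over $E$, and a proper surjection $\pi:P=\Pbar\setminus D\to X$.
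\item\label{x2} A polarizable integral variation of Hodge structures on $P(\C)$ with unipotent local monodromy. For each prime $\ell$, there is a $\Z_\ell$-local system $\V_\ell$ on $X$ whose pullback to $P_\C$ is the $\ell$-adic local system of the variation. The Deligne extension $(\cV,\nabla,\Fil^\bullet)$ of the variation to $\Pbar$ is defined over $E$. The \emph{Griffiths bundle} is $\omega=\bigotimes_i\det\Fil^i\cV$, where $i$ runs over a fixed finite interval containing the jumps of the filtration.
\item\label{x3} For every $p$ and every $F\supset E$, the local system $\pi^*\V_p$ on $P_F^\an$ is de Rham. Possibly after a finite extension of $F$, we have $\Ddr(\pi^*\V_p)\cong\cV|_{P_F^\an}$ as filtered flat bundles.
\item\label{x4} A locally closed embedding $X\subset\PP^n_E$, with $\pi^*\cO(1)\cong\omega^\nu|_P$ for some $\nu\geq1$.
\item\label{x5} This embedding can be chosen so that the closure of $X$ is $X^\BB$, and so that both $\pi$ and the isomorphism in \ref{x4} extend over $\Pbar$.
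\end{enumerate}

\emph{Shimura varieties.} As in \cite[\S2]{BOSY}, the level is neat. We take $P=X$, a smooth projective toroidal compactification $\Pbar$ over $E$ \cite{Pink}, and the local systems attached to the Lie algebra of the adjoint group. Property \ref{x3} is \cite[Theorem 1.2]{LZ} together with \cite[Theorem 1.5]{DLLZ}. Here $\Fil^1\cV\cong\Omega^1_{\Pbar}(\log D)$ and $\Fil^0\cV=(\Fil^1\cV)^\perp$, so up to torsion $\omega$ is the square of the log canonical bundle. Thus \ref{x4} and \ref{x5} hold by \cite{BB} and \cite[Proposition 3.4]{Mumford}.\footnote{It is enough that the arithmetic groups involved have torsion-free image in the adjoint group. The local systems then still exist on $X$, and one takes for $P$ a cover of neat level.}

\emph{Geometric period images.} We recall the definition from \cite{BST} and \cite[\S2]{BOSY}. One starts with a smooth projective family over a smooth connected quasi-projective $E$-variety $P_0$. One takes the variation on its cohomology in a fixed degree, modulo torsion, and assumes that the monodromy is neat. The period map extends to a proper map on a smooth partial compactification $P\supset P_0$, and $\pi:P\to X$ is its Stein factorization. The variety $X$ may be singular. It is defined over $E$, and the local systems and the Griffiths bundle descend to it \cite{BST}. After blowing up, we may assume that $\Pbar\setminus P$ and $\Pbar\setminus P_0$ are strict normal crossings divisors.

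Property \ref{x3} holds over $P_0$ by the relative de Rham comparison theorem \cite[Theorem 8.8]{Scholze}, and then over $P$ by \ref{rh1} and the uniqueness in \ref{rh2}. Property \ref{x4} is the ampleness of the Griffiths bundle on $X$ \cite[Theorem 1.1]{BBT}. Property \ref{x5} is \cite[Theorem 1.2 and Corollary 1.4]{BFMT}; it holds over $E$ because $X^\BB=\Proj\bigoplus_jH^0(\Pbar,\omega^j)$. For period images, \ref{x5} is not used in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:CY}
For every $p$ and every $F\supset E$, there is a $\Z_p$-local system $\bL$ on $X$ such that $\pi^*\bL$ is unipotent and of CY type, with $\lambda(\pi^*\bL)\cong\omega^{-1}$ on $\Pbar_F^\an$.
\end{lemma}

\begin{proof}
Let $r_i$ be the rank of $\Fil^i\cV$. The last nonzero step of the filtration on $\bigotimes_i\bigwedge^{r_i}\cV$, say $\Fil^w$, is the line bundle $\omega$. Put
\[
\bL=\Bigl(\bigotimes\nolimits_i\bigwedge\nolimits^{r_i}\V_p\Bigr)^{\vee}(-w).
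\]
The assertions can be checked after a finite extension of $F$. For the last one, this uses GAGA and the injectivity of the Picard group of a projective variety under field extension. By \ref{x3} and the uniqueness in \ref{rh2}, we may therefore assume that $\Dlog(\pi^*\V_p)\cong\cV$. Now apply Lemma \ref{lem:unip}(1).
\end{proof}

\section{The good reduction locus}\label{sec:good}

In this section $X$ is a period image. Let $\scrX$ be a separated model of $X$ of finite type over some $\cO_E[1/N]$, for instance the integral canonical model of \cite{BST}. Any two such models agree after enlarging $N$. The \emph{good reduction locus} $X^\good\subset X_F^\an$ is the generic fiber of the $p$-adic completion of $\scrX_{\cO_F}$. It is an open subspace, and its set of classical points is $\scrX(\cO_{\Fbar})$.

Fix a prime $\ell$ and let $r$ be the rank of $\V_\ell$. We choose $N$ divisible by $\ell\cdot|\GL_r(\F_\ell)|$, and such that over $\cO_E[1/N]$:
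\begin{itemize}
\item the embedding in \ref{x4} spreads out to a locally closed embedding $\scrX\subset\PP^n$;
\item $(\Pbar,D)$ spreads out to a smooth projective scheme $\overline\scrP$ with a relative strict normal crossings divisor $\scrD$, and $\pi$ spreads out to a proper map $\scrP=\overline\scrP\setminus\scrD\to\scrX$;
\item the family over $P_0$ spreads out to a smooth projective family over a fiberwise dense open subscheme $\scrP_0\subset\scrP$.
\end{itemize}
The local system $\pi^*\V_\ell$ extends over $\scrP_0$, and hence, by purity of the branch locus, to a local system $\W$ on $\scrP$. It is pointwise pure on $\scrP_0$ by the Weil conjectures, and hence on $\scrP$ by \cite[1.8.10]{Deligne}.

Let $p\nmid N$. Then every group $\GL_r(\Z/\ell^j)$ has order prime to $p$. We write $\widehat\Z'(1)=\varprojlim_{p\nmid m}\mu_m$. We use two classical theorems.
\begin{itemize}
\item A connected finite \'etale Galois cover of a closed annulus over $C$, of degree $m$ prime to $p$, is given by an $m$th root of the coordinate \cite[Theorem 6.3.5]{Berkovich}.
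\item Since $\W$ is pure, the pullback of $\W\otimes\Q_\ell$ to any smooth connected curve over an algebraically closed field of characteristic $p$ is semisimple \cite[3.4.1(iii) and 3.4.12]{Deligne}.
\end{itemize}

The following lemma is the N\'eron--Ogg--Shafarevich argument of \cite{PST}.

\begin{lemma}\label{lem:NOS}
Let $K$ be a complete discretely valued extension of $F$, and let $x\in P(K)\setminus\scrP(\cO_K)$. Then some element of the inertia group of $K$ acts on $\W_x$ by a nontrivial unipotent operator.
\end{lemma}

\begin{proof}
The point $x$ extends to $\overline\scrP(\cO_K)$ and specializes into $\scrD$. Let $A$ be the strict henselization of $\overline\scrP$ at the specialization, and let $t_1,\dots,t_j\in A$ define the components of $\scrD$ through it. Let $m_i>0$ be the valuation of $t_i(x)$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the restriction of $\W$ to $\Spec A[1/t_1\cdots t_j]$ is a representation of $\widehat\Z'(1)^j$, the Galois group of the tower of prime-to-$p$ roots of the $t_i$. It is thus given by commuting operators $T_1,\dots,T_j$, and a suitable element of inertia acts by $T=\prod_iT_i^{m_i}$.

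The stratum $t_1=\dots=t_j=0$ of $\Spec A$ has a point of characteristic zero, and the same tower computes the local monodromy there. So we may take the $T_i$ to be the local monodromy operators of the complex variation at a point of the corresponding stratum of $D(\C)$. Then $T$ is unipotent. It is the monodromy along a holomorphic punctured disc in $P(\C)$ that approaches $D$ with contact orders $m_i$. If $T=1$, the period map of this disc extends over the puncture \cite[(4.11)]{Schmid}. This contradicts the properness of the period map on $P(\C)$.
\end{proof}

\begin{proposition}\label{prop:allgood}
Let $p\nmid N$. If the image of $f:(\Dstar)^a\times\sD^b\to X_F^\an$ meets $X^\good$, then $f$ maps every classical point into $X^\good$.
\end{proposition}

\begin{proof}
The nonempty open set $f^{-1}(X^\good)$ contains a classical point. Good reduction is unaffected by enlarging $F$. We can pass between any two classical points by changing one coordinate at a time, and each step takes place inside a copy of $\Dstar$. So it is enough to consider $f:\Dstar\to X_F^\an$ and $x,y\in\Dstar(F)$ with $f(x)$ good, and to show that $f(y)$ is good. We may assume that the residue field $k$ of $F$ is algebraically closed, and that $f(x)$ and $f(y)$ lift to $P(F)$. The lift of $f(x)$ lies in $\scrP(\cO_F)$ by properness of $\scrP\to\scrX$. Hence $\Gal_F$ acts trivially on the stalk of $f^*\V_\ell$ at $x$.

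Let $z$ be the coordinate on $\Dstar$ and put $t=z/x$. Consider the torsor of bases of $f^*\V_\ell/\ell^j$, and pull it back to the cover given by $t^{1/m}$, where $m=|\GL_r(\Z/\ell^j)|$. By Berkovich's theorem, it becomes trivial over $C$ on each closed annulus containing the point $t^{1/m}=1$. Its fiber at that point consists of $F$-points, so its components are geometrically connected, and it is already trivial over $F$. Trivializations normalized at that point are compatible as the annulus and $j$ vary. Thus $f^*\V_\ell$ is induced from the tower $(t^{1/m})_{p\nmid m}$ by a homomorphism $\widehat\Z'(1)\to\GL_r(\Z_\ell)$. Let $\Gamma$ be its image, an abelian group.

Let $K$ be the completion of $F(t)$ for the Gauss norm. It is discretely valued with residue field $k(t)$, and it defines a point of $\Dstar$. The extensions $K(t^{1/m})/K$ are unramified of degree $m$. So at this point inertia acts trivially on $f^*\V_\ell$, and $\Gal_K$ has image $\Gamma$. Lift the resulting $K$-point of $X$ to $P(K')$, with $K'/K$ finite. By Lemma \ref{lem:NOS}, the lift lies in $\scrP(\cO_{K'})$. Its reduction spreads out to a map from a smooth connected $k$-curve to $\scrP$, along which the monodromy group of $\W$ is a finite index subgroup $\Gamma'\subset\Gamma$.

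By Deligne's theorem, $\Gamma'$ acts semisimply. As it is abelian, all its elements are semisimple. Hence $\Gamma$ contains no nontrivial unipotent element. Since $\Gal_F$ acts on the stalk at $y$ through $\Gamma$, Lemma \ref{lem:NOS} shows that $f(y)$ is good.
\end{proof}

\section{Boundedness of the intrinsic norm}\label{sec:norm}

From now on $p$ is arbitrary. Let $(M,D)$ be a rigid-analytic log smooth pair over $F$, and $\bL$ a local system of CY type on $M^\circ$. Let $x$ be a classical point of $M^\circ$, with field of definition $F_x$. By \ref{rh1} we have
\[
\lambda(\bL)_x=\gr^0\Ddr(\bL_x)\otimes_{F_x}\Fbar\ \hookrightarrow\ \bL_x\otimes_{\Z_p}\gr^0B_{\mathrm{dR}}=\bL_x\otimes_{\Z_p}C.
\]

\begin{definition}[cf.\ \cite{PST}]
The \emph{intrinsic norm} $\|\cdot\|$ on $\lambda(\bL)_x$ is the restriction of the sup norm on $\bL_x\otimes C$ with respect to any $\Z_p$-basis of $\bL_x$. We use the same symbol for the induced norms on tensor powers.
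\end{definition}

The definition involves only the stalk $\bL_x$. So for any map $h:U\to M^\circ$ from a smooth rigid-analytic variety, the canonical isomorphism
\begin{equation}\label{eq:isometry}
h^*\lambda(\bL)\cong\lambda(h^*\bL)
\end{equation}
of line bundles on $U$ is an isometry at every classical point.

\begin{proposition}\label{prop:bounded}
Suppose that $M$ is quasi-compact, and that $\bL$ is unipotent and of CY type. Let $s$ be a nowhere vanishing section of $\lambda(\bL)^\nu$ on $M$. Then $\|s\|\asymp1$ on $M^\circ(\Fbar)$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many affinoids on which $\lambda(\bL)$ is free. A unit on an affinoid has absolute value $\asymp1$. We may therefore assume that $M$ is affinoid and $\nu=1$.

Lift $s$ to a section $e$ of $\Dlog(\bL)$. By Lemma \ref{lem:unip}(1), $\Fil^0\Dlog(\bL^\vee)$ is the annihilator of $\Fil^1\Dlog(\bL)$, which is the dual of $\lambda(\bL)$. So it has a section $e'$ with $\langle e,e'\rangle=1$. Reducing $e$ and $e'$ modulo $\Fil^1\OB$ gives sections
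\[
u\in(\widehat\bL\otimes\OC)(M),\qquad u'\in(\widehat\bL^\vee\otimes\OC)(M),\qquad\langle u,u'\rangle=1.
\]
Because $\Fil^0$ is all of $\Dlog(\bL)$, the section $\nabla e$ lies in $\widehat\bL\otimes\Fil^0\OB\otimes\Omega^1_M(\log D)$. Its image in $\gr^{-1}$ is therefore zero. By \ref{rh3}, $u$ is a section of $\widehat\bL\otimes\hO$.

Choose an affinoid \'etale cover of $M$ with toric charts. Over it, form the tower of \ref{rh3} together with the covers trivializing every $\bL/p^j$. The limit is a quasi-compact pro-Kummer \'etale cover $\widetilde M\to M$, on which $\widehat\bL$ is constant and $\OC$ is a polynomial algebra over $\hO$. In a basis of $\widehat\bL$ and its dual basis, write $u=(u_i)$ and $u'=(u_i')$. Let $v_i\in\hO(\widetilde M)$ be the constant term of $u_i'$. The $u_i$ already lie in $\hO(\widetilde M)$, so taking constant terms in $\langle u,u'\rangle=1$ gives
\begin{equation}\label{eq:unit}
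\sum\nolimits_iu_iv_i=1.
\end{equation}
By quasi-compactness, there is an integer $c\geq0$ such that all $p^cu_i$ and $p^cv_i$ lie in $\hO^+(\widetilde M)$.

Let $x\in M^\circ(\Fbar)$, and lift it to a $C$-point $\tilde x$ of $\widetilde M$. The map of period sheaves that identifies $x^*\Ddr(\bL)$ with $\Ddr(\bL_x)$ is evaluation at $\tilde x$ on the subsheaf $\hO\subset\OC$. So the image of $s(x)$ in $\bL_x\otimes C$ is the vector $(u_i(\tilde x))_i$, and
\[
\|s(x)\|=\max_i|u_i(\tilde x)|\leq|p|^{-c}.
\]
On the other hand, \eqref{eq:unit} gives $1\leq\|s(x)\|\cdot\max_i|v_i(\tilde x)|\leq\|s(x)\|\cdot|p|^{-c}$.
\end{proof}

\section{Proof of the extension theorem}\label{sec:proof}

\subsection{Maps to projective space}

The fiber of $\cO(-1)$ at a classical point of $\PP^n$ is a line in $\Fbar^{\,n+1}$, and so carries the sup norm. We call this the \emph{standard norm}. We write $|\cdot|$ for it and for the induced norm on $\cO(-d)$.

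\begin{lemma}\label{lem:criterion}
Let $(B,\Delta)$ be a rigid-analytic log smooth pair, $\overline X\subset\PP^n_F$ a closed subvariety, and $f:B^\circ\to\overline X{}^\an$ a map. Let $U\subset B^\circ$ be the complement of a nowhere dense closed analytic subset of $B^\circ$. Suppose that, for some $d\geq1$, the bundle $f^*\cO(-d)$ has a section $\sigma$ over $U$ with $|\sigma|\asymp1$. Then $f$ extends to a map $B\to\overline X{}^\an$.
\end{lemma}

\begin{proof}
The $d$th Veronese embedding pulls $\cO(-1)$ back to $\cO(-d)$ isometrically, so we may assume that $d=1$. Then $\sigma$ is a vector $(g_0,\dots,g_n)$ of analytic functions on $U$, with $f=[g_0:\dots:g_n]$ and $\max_i|g_i|\asymp1$. By the Riemann extension theorem, the $g_i$ extend first to $B^\circ$ and then to $B$. At each step both bounds persist by density. So the $g_i$ have no common zero on $B$, and they define a map $B\to\PP^{n,\an}$. By density again, this map extends $f$ and satisfies the equations of $\overline X$.
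\end{proof}

\subsection{A general extension theorem}

\begin{theorem}\label{thm:general}
Let $X\subset\PP^n_F$ be a locally closed subvariety with closure $\overline X$, and let $\bL$ be a $\Z_p$-local system on $X$. Let $(\Pbar,D)$ be an algebraic log smooth pair over $F$, and $\pi:P=\Pbar\setminus D\to X$ a surjection such that $\pi^*\bL$ is unipotent and of CY type. Let $M\subset\Pbar^\an$ be a quasi-compact open subspace such that $\pi|_{M^\circ}$ extends to a map $\bar\pi:M\to\PP^{n,\an}$ with
\begin{equation}\label{eq:polarization}
\bar\pi^*\cO(-1)\cong\lambda(\pi^*\bL)^\nu|_M\qquad\text{for some }\nu\geq1.
\end{equation}
Let $(B,\Delta)$ be a rigid-analytic log smooth pair over $F$, and $f:B^\circ\to X^\an$ a map such that $\pi^{-1}(f(x))\subset M(\Fbar)$ for all $x\in B^\circ(\Fbar)$. Then $f$ extends to a map $B\to\overline X{}^\an$.
\end{theorem}

\begin{proof}
\emph{Step 1: the target.} We claim that, under \eqref{eq:polarization}, the ratio of the intrinsic norm to the standard norm is $\asymp1$ on $M^\circ(\Fbar)$. Let $x_0,\dots,x_n$ be the homogeneous coordinates. The space $M$ is covered by the $n+1$ quasi-compact opens $M_i=\bar\pi^{-1}\{|x_j|\leq|x_i|\text{ for all }j\}$. On $M_i$, the generator $(x_0/x_i,\dots,x_n/x_i)$ of $\bar\pi^*\cO(-1)$ has standard norm $1$. Its intrinsic norm is $\asymp1$ by Proposition \ref{prop:bounded}. This proves the claim.

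\medskip
\emph{Step 2: the source.} Extensions of $f$ are unique, so we may work locally on $B$. Since $\pi$ is surjective, each stalk of $f^*\bL$ at a classical point becomes a stalk of $\pi^*\bL$ after a finite field extension. Such an extension affects neither the de Rham property nor the Hodge numbers. So $f^*\bL$ is de Rham and of CY type, by \ref{rh1}.

By Lemma \ref{lem:unip}(2), we may assume that there is a finite Kummer cover $\kappa:B_1\to B$, \'etale over $B^\circ$, such that $\bL_1=\kappa^*f^*\bL$ is unipotent. As $\kappa$ is finite, the line bundle $\lambda(\bL_1)$ is trivial locally on $B$. We may thus assume that $B$ is a connected affinoid and that $\lambda(\bL_1)$ has a generator $s$ on $B_1$. By Proposition \ref{prop:bounded}, $\|s\|\asymp1$ on $B_1^\circ(\Fbar)$.

\medskip
\emph{Step 3: comparison.} Let $Z\subset X$ be the Zariski closure of the image of $f$. It is irreducible, since $B^\circ$ is smooth and connected. Choose a closed point in the fiber of $\pi$ over the generic point of $Z$. As we are in characteristic zero, it spreads out to a finite \'etale cover $Z_1\to Z_0$ of a dense open $Z_0\subset Z$, with an $X$-morphism $Z_1\to P$. The open set $U=f^{-1}(Z_0^\an)$ is the complement of a nowhere dense closed analytic subset of $B^\circ$. Put
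\[
U_1=B_1\times_BU\times_{Z_0^\an}Z_1^\an.
\]
The projection $q:U_1\to U$ is finite \'etale, of some degree $d\geq1$. We also have maps $\alpha:U_1\to B_1^\circ$ and $\beta:U_1\to P^\an$, with
\[
f\kappa\alpha=fq=\pi\beta.
\]
By hypothesis $\beta$ sends classical points into $M$. Since $M$ is quasi-compact, $\beta$ factors through $M^\circ$. By \eqref{eq:isometry}, we have isometries
\[
\alpha^*\lambda(\bL_1)\cong\lambda(q^*f^*\bL)\cong\beta^*\lambda(\pi^*\bL).
\]
Through these and \eqref{eq:polarization}, $\varepsilon=\alpha^*s^\nu$ is a section of $q^*f^*\cO(-1)$. By Step 2 we have $\|\varepsilon\|\asymp1$, so by Step 1 we have $|\varepsilon|\asymp1$.

Let $\sigma=\mathrm{Nm}_{U_1/U}(\varepsilon)$. This is a section of $f^*\cO(-d)$ over $U$, and
\[
|\sigma(x)|=\prod_{q(y)=x}|\varepsilon(y)|\asymp1\qquad\text{for }x\in U(\Fbar).
\]
Lemma \ref{lem:criterion} now shows that $f$ extends.
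\end{proof}

\subsection{Proofs of the main results}

We apply Theorem \ref{thm:general} to $X_F$, with the map $\pi$ of \ref{x1} and the local system $\bL$ of Lemma \ref{lem:CY}.

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and Theorem \ref{thm:allp}]
Use the embedding of \ref{x5} and take $M=\Pbar_F^\an$. Then \eqref{eq:polarization} holds by Lemma \ref{lem:CY}, the condition on $f$ is vacuous, and $\overline X=X_F^\BB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Use the embedding of \ref{x4} and the integer $N$ of Section \ref{sec:good}. Let $M\subset P_F^\an$ be the generic fiber of the $p$-adic completion of $\scrP_{\cO_F}$. It is a quasi-compact open subspace, and \eqref{eq:polarization} holds on it by Lemma \ref{lem:CY}. By Proposition \ref{prop:allgood}, $f$ sends every classical point $x$ into $\scrX(\cO_{\Fbar})$. Since $\scrP\to\scrX$ is proper, $\pi^{-1}(f(x))\subset\scrP(\cO_{\Fbar})=M(\Fbar)$. Theorem \ref{thm:general} therefore gives an extension $\bar f:\sD^{a+b}\to\overline X{}^\an$.

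The set $\scrX(\cO_{\Fbar})$ consists of the points of $\overline X(\Fbar)$ whose reduction in $\PP^n$ lies in $\scrX$. Reduction is locally constant for the $p$-adic topology, so this set is closed. By density, it contains the image under $\bar f$ of every classical point. The closed analytic subset $\bar f^{-1}(\overline X\setminus X)$ thus has no classical points, and is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
This is Borel's argument. Let $S_1\to S$ be a resolution of singularities, and choose a log smooth compactification of $S_1$. By Theorem \ref{thm:allp}, the composite $S_1^\an\to X_F^\an$ extends to the compactification, so it is algebraic by GAGA. The image of $S_1$ in $S\times X_F$ is then a reduced closed subvariety whose analytification is the graph of the given map. Its projection to $S$ is an isomorphism, because it becomes one after analytification.
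\end{proof}

\begin{remark}\label{rem:imperfect}
The results also hold if the residue field of $F$ is imperfect. Choose a complete discretely valued extension $F'/F$ with perfect residue field. It suffices to show that a map $f:B^\circ\to\PP^{n,\an}$ extends if $f_{F'}$ does. We may assume that $B$ is affinoid, with ring $A$, and we put $A'=A\widehat\otimes_FF'$. The extension of $f_{F'}$ is a line subbundle $L'\subset A'^{\,n+1}$. Let $L\subset A^{n+1}$ be the module of vectors whose value at each classical point $x\in B^\circ$ lies on the line $f(x)$. Then $L\subset L'$ by density. Since $F$ is discretely valued, the Banach space $F'$ has a topological basis over $F$. The coefficients of any element of $L'$ in this basis lie in $L$. Submodules of $A'^{\,n+1}$ are closed, so $L$ generates $L'$. As $A\to A'$ is faithfully flat, $L$ is a line subbundle, and it defines the extension of $f$.
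\end{remark}

\end{document}
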